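\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\id}{\mathrm{id}}
\begin{document}
\title{Is every game close to a game with a unique equilibrium?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that in any finite game without duplicate actions, an arbitrarily small amount of incomplete information can make the equilibrium unique and strict. The perturbed game has a common prior and finitely many types, and with probability close to one all players know that their payoffs are the original ones. No strategic complementarity is assumed. The limits of these unique equilibria form a nonempty compact convex set, and we prove that a closed set of outcomes is robust in the sense of Kajii and Morris if and only if it contains this set. Thus there is a smallest closed robust set. We also show that robustness and strict robustness coincide in generic games.\\

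\noindent JEL classification C72, D82
\end{abstract}

A game with several strict equilibria keeps all of them when its payoffs are slightly changed. It may lose all but one when the players become slightly unsure of each other's payoffs, as in Rubinstein (1989) and Carlsson and van Damme (1993). We ask whether every finite game has a small perturbation of this kind with a unique equilibrium. ``Small'' is meant as in Kajii and Morris (1997): there is a common prior, and with high prior probability all players know that their own payoffs are unchanged. We also ask whether such perturbations account for every failure of robustness to incomplete information.

Uniqueness has been obtained in special classes of games, notably generic $2\times2$ games (Carlsson and van Damme, 1993), games with a strictly $\mathbf p$-dominant equilibrium with $\sum_i p_i\le 1$ (Morris, Rob and Shin, 1995; Kajii and Morris, 1997), and supermodular games (Frankel, Morris and Pauzner, 2003). Weinstein and Yildiz (2007) treat general games, but they compare belief hierarchies in the product topology, which gives no control on prior probabilities. Oyama and Tercieux (2010) control prior probabilities but drop the common prior. On the second question, Morris and Ui (2005) give sufficient conditions for a set to be robust. The closest results to ours are those of Oyama and Takahashi (2020) and Morris, Oyama and Takahashi (2023, 2024), who characterize robustness and unique implementation in supermodular games with two actions per player. See Morris and Ui (2026) for a recent account.

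We answer both questions positively, for any number of players and actions. The only assumption on payoffs is that no player has two actions that always give her the same payoff.

The closing steps of the proof draw on Viossat (2008). He proves that uniqueness of correlated equilibrium survives payoff perturbations, and traces this to three properties. Equilibria vary upper semi-continuously; their set has a linear structure, so that two equilibria span a segment of equilibria; and a unique equilibrium is quasi-strict, so that nearby equilibria have the same support. For Nash equilibrium the last two properties fail in general. Our point is that the information structure can supply substitutes for them. If the players observe an irrelevant location with a wide noise, then an equilibrium and its translate span a segment of approximate equilibria. This forces all approximate equilibria that matter topologically into a single connected set. Rare types can then remove every equilibrium outside a small neighborhood of one point, and strictness leaves a single equilibrium in that neighborhood. Viossat's openness result for games with a unique and strict equilibrium provides the last step. His dual reduction argument is not needed.

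Section 1 states the results and section 2 proves them. Section 3 draws some consequences, compares robustness with strict robustness, and indicates what is left open.

\section{Definitions and main results}

Let $G$ be a finite game with players $i=1,\dots,n$, action sets $A_i$ and payoff functions $g_i:A=\prod_jA_j\to\R$. We assume that $n\ge2$ and that each player has at least two actions. The game has \emph{no duplicate actions} if $g_i(a_i,\cdot)\ne g_i(a_i',\cdot)$ for every $i$ and all $a_i\ne a_i'$. Payoffs are extended multilinearly. We write $|\cdot|$ for the maximum norm and $\#$ for cardinality.

An \emph{elaboration} of $G$ is a Bayesian game $\E=(T,P,u)$ with the same players and actions, countable type sets $T_i$, a prior $P$ on $T=\prod_iT_i$ giving positive probability to each type, and bounded payoffs $u_i:A\times T\to\R$. It is \emph{finite} if $T$ is finite. A type $t_i$ is \emph{normal} if $u_i(\cdot,t_i,t_{-i})=g_i$ whenever $P(t_i,t_{-i})>0$. We call $\E$ an \emph{$\varepsilon$-elaboration} if all players are normal with probability at least $1-\varepsilon$.

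A strategy profile $\sigma$ gives a mixed action $\sigma_i(t_i)$ to each type. Its \emph{outcome} is the element of $\Delta(A)$ defined by
$$a\mapsto\sum_{t\in T}P(t)\prod_i\sigma_i(t_i)(a_i).$$
Equilibrium means Bayesian Nash equilibrium in mixed strategies. An equilibrium is \emph{strict} if every type has a single best reply to it.\\

\noindent\emph{Definition} (Kajii and Morris, 1997; Morris and Ui, 2005). \textit{A closed set $\M\subseteq\Delta(A)$ is \emph{robust} if for every $\delta>0$ there is $\varepsilon>0$ such that every $\varepsilon$-elaboration has an equilibrium whose outcome is within $\delta$ of $\M$.}\\

The first result applies to $G$ itself, with $\varepsilon=0$, and also to each of its finite elaborations.

\begin{proposition}\label{main}
Let $G$ have no duplicate actions, let $\E$ be a finite $\varepsilon$-elaboration of $G$, and let $\delta>0$. There is a finite $(\varepsilon+\delta)$-elaboration of $G$ with exactly one equilibrium. This equilibrium is strict, and its outcome is within $\delta$ of an equilibrium outcome of $\E$.
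\end{proposition}

Consider the finite $\varepsilon$-elaborations whose equilibrium is unique and strict. Let $L_\varepsilon$ be the closure of the set of their equilibrium outcomes, and put
$$L(G)=\bigcap_{\varepsilon>0}L_\varepsilon .$$

\begin{proposition}\label{char}
Let $G$ have no duplicate actions. Then $L(G)$ is a compact convex set of correlated equilibria, and it contains a Nash equilibrium. A closed set $\M\subseteq\Delta(A)$ is robust if and only if $L(G)\subseteq\M$.
\end{proposition}

\section{Proof}

Fix $G$, $\E$ and $\delta$ as in proposition \ref{main}. We first replace best replies by a continuous map (lemma \ref{smooth}). We then add noisy signals about a location on a long interval. Among the components of the resulting set of approximate fixed points, only one has nonzero degree, and it contains a profile that ignores the signals (lemma \ref{one}). Hence a correction of the map, small except at the ends of the interval, leaves this profile as the only fixed point (lemma \ref{correct}). Rare types can carry out the correction (lemma \ref{control}), and the game so obtained has a unique and strict equilibrium (lemma \ref{unique}). Finally we realize this game as an elaboration.

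We use $\tau$ for a type of $\E$, and $i$ for the player it belongs to. Let $X=\prod_\tau\Delta(A_i)$ be the set of strategy profiles of $\E$, let $X^\circ$ be its relative interior, and let $c\in X^\circ$ be the profile in which every type mixes uniformly. For $\sigma\in X$, let $V_\tau(\sigma)\in\R^{A_i}$ list the interim payoffs of the actions of $\tau$ against $\sigma$. Put $V=(V_\tau)_\tau$.

We start with a version of Harsanyi's (1973) payoff shocks that can be produced by changing beliefs only. Fix $\eta\in(0,1)$. For $\nu$ in the cube $Q_i=[0,1]^{A_{-i}}$, define $e_i(\nu)\in\R^{A_i}$ by
$$e_i(\nu)(a_i)=\eta\sum_{a_{-i}}\nu(a_{-i})\,g_i(a_i,a_{-i}).$$
Let $p\in\R^{A_i}$. As $G$ has no duplicate actions, equality of two given coordinates of $p+e_i(\nu)$ confines $\nu$ to a hyperplane. Call these the \emph{tie hyperplanes} of $p$. Let $b_i(p)\in\Delta(A_i)$ be the law of the action maximizing $p+e_i(\nu)$ when $\nu$ is uniform on $Q_i$.

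\begin{lemma}\label{smooth}
The map $b_i$ is continuous. Given $\gamma>0$ and finitely many hyperplanes, there are points $\nu_1,\dots,\nu_M\in Q_i$ outside these hyperplanes with the following property. If $p\in\R^{A_i}$ and each $x_m\in\Delta(A_i)$ is supported on maximizers of $p+e_i(\nu_m)$, then
$$\Big|\frac1M\sum_{m=1}^Mx_m-b_i(p)\Big|\le\gamma .$$
\end{lemma}

\begin{proof}
If $\nu$ is outside the tie hyperplanes of $p$, the maximizer does not change when $p$ moves slightly. Continuity follows by dominated convergence.

Cut $Q_i$ into $M$ equal subcubes and pick one point $\nu_m$ in each, outside the given hyperplanes. The subcubes that meet a tie hyperplane of $p$ lie in at most $(\#A_i)^2$ slabs whose width tends to zero with the mesh. For a fine mesh their total volume is at most $\gamma$, whatever $p$. On any other subcube the maximizer is unique and constant.
\end{proof}

For a family $p=(p_\tau)_\tau$ of payoff vectors, put
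$$b(p)=(b_i(p_\tau))_\tau,\qquad B(p)=(1-\eta)\,b(p)+\eta c\in X^\circ .$$
At a fixed point of $B\circ V$, each type puts probability at least $1-\eta$ on actions that are optimal up to $O(\eta)$. By compactness of $X$,
\begin{equation}\label{near}
\text{as $\eta\to0$, the fixed points of $B\circ V$ approach the equilibria of $\E$,}
\end{equation}
in the sense that their largest distance to the equilibrium set tends to zero. From now on,
$$\gamma=\frac{\eta}{3\max_i\#A_i}.$$

Next we introduce the location. Let $w\ge2$ be an integer. For a sequence $z=(z_s)$ of elements of $X$, define
$$\bar z_\theta=\frac1w\sum_{k=0}^{w-1}z_{\theta+k},\qquad
\pi_s(z)=\frac1w\sum_{k=0}^{w-1}V(\bar z_{s-k}),\qquad
\Phi_s(z)=B(\pi_s(z)).$$
The interpretation is that a location $\theta$ is drawn uniformly, each player observes $\theta$ plus an independent noise uniform on $\{0,\dots,w-1\}$, and $z_s$ is played after signal $s$. Then $\pi_s(z)$ gives the interim payoffs after signal $s$. This is the signal structure of a global game, except that $\theta$ does not affect payoffs. The same double average appears in coding theory as spatial coupling (Kudekar, Richardson and Urbanke, 2011).

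The map $V$ is Lipschitz on $X$, and $B$ is uniformly continuous on the convex hull of $V(X)$. We may therefore fix $w$ so large that
\begin{equation}\label{wide}
|\bar z_\theta-\bar z'_\theta|\le1/w\ \text{ for all }\theta
\quad\Longrightarrow\quad
|\Phi_s(z)-\Phi_s(z')|<\gamma\ \text{ for all }s.
\end{equation}

Fix an integer $\ell\ge w$ and let $S=\{2-w,\dots,\ell+w-1\}$. The signals $1,\dots,\ell$ are \emph{inner} and the other elements of $S$ are \emph{outer}. For inner $s$, $\Phi_s(z)$ depends only on coordinates in $S$. Define
$$U=\{z\in(X^\circ)^S:\ |z_s-\Phi_s(z)|<\gamma\text{ for every inner }s\},$$
and define $H$ on $X^S$ by
$$H_s(z)=z_s-\Phi_s(z)\ \text{ for inner }s,\qquad H_s(z)=z_s-c\ \text{ for outer }s.$$
We regard the affine hull of $X$ as a Euclidean space with origin $c$, so that $U$ is open.

If $O$ is a bounded open subset of a Euclidean space $E$ and $h:O\to E$ is continuous with a compact zero set, $\deg(h,O)$ denotes its Brouwer degree at $0$. Besides additivity, homotopy invariance and the product formula, we use two classical facts.

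\begin{itemize}
\item[(D1)] If $O$ is connected, $\dim E\ge2$ and $\deg(h,O)=0$, then $h$ can be changed on a compact subset of $O$ into a continuous map without zeros.
\item[(D2)] Let $q$ be prime and let $\rho$ be a linear map with $\rho^q=\id$, $\rho(O)=O$ and $h\circ\rho=\rho\circ h$. If $\rho$ fixes no zero of $h$, then $q$ divides $\deg(h,O)$.
\end{itemize}

Fact (D1) is Hopf's extension theorem (Hirsch, 1976, chapter 5, section 1), applied to a compact connected submanifold with boundary of $O$ whose interior contains the zeros.

We recall why (D2) holds. Shrink $O$ to an invariant neighborhood of the zeros on whose closure $h$ is continuous and $\rho$ acts freely. By approximation and averaging, assume $h$ smooth. Cover this closure by finitely many sets $\{\psi_j>0\}$, where $\psi_j$ is smooth and its support is disjoint from its images under $\rho,\dots,\rho^{q-1}$. Add to $h$ the equivariant map $\sum_j\sum_{k=0}^{q-1}\psi_j(\rho^{-k}z)\rho^kv_j$. The derivative with respect to the vectors $(v_j)$ is onto, so by Sard's theorem all zeros are regular for almost all small $(v_j)$. They come in orbits of $q$ points with conjugate Jacobians.

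The next lemma is the heart of the proof. The zeros of $H$ form a compact subset of $U$. So $d(C)=\deg(H,C)$ is defined for every connected component $C$ of $U$, and only finitely many components contain a zero.

\begin{lemma}\label{one}
Exactly one component $C$ of $U$ has $d(C)\ne0$. It has degree $1$, and it contains a constant sequence $z^*=(\sigma^*,\dots,\sigma^*)$ with $\sigma^*=B(V(\sigma^*))$.
\end{lemma}

\begin{proof}
Since $\id-H$ maps the convex set $X^S$ into its interior, $\sum_Cd(C)=1$.

Let $N=\#S$ and let $q\ge2N$ be prime. Identify $X^q$ with the set of $q$-periodic sequences. The map $\Phi=(\Phi_s)$ sends $X^q$ into $(X^\circ)^q$, and it commutes with the shift $(\rho z)_s=z_{s+1}$.

Let $z$ be a periodic fixed point of $\Phi$. Then so is $\rho z$. Let $z'=(1-\lambda)z+\lambda\rho z$ with $0\le\lambda\le1$. Two consecutive averages $\bar z_\theta$ and $\bar z_{\theta+1}$ differ by at most $1/w$. Hence (\ref{wide}) applies to the pairs $(z,z')$ and $(\rho z,z')$, and
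$$|z'_s-\Phi_s(z')|\le(1-\lambda)|\Phi_s(z)-\Phi_s(z')|+\lambda|\Phi_s(\rho z)-\Phi_s(z')|<\gamma .$$
Thus the restriction to $S$ of the segment from $z$ to $\rho z$ lies in $U$. By iteration,
\begin{equation}\label{slide}
\text{all the restrictions $(\rho^kz)|_S$ lie in the same component of $U$.}
\end{equation}

Now let $C$ and $C'$ be components of nonzero degree. The blocks $S$ and $S+N$ are disjoint modulo $q$. Put
$$O=\{z\in(X^\circ)^q:\ z|_S\in C,\ (\rho^Nz)|_S\in C'\}.$$
For $\lambda\in[0,1]$, let $\Phi^\lambda_s=\Phi_s$ if $s$ or $s-N$ is inner (modulo $q$), and let $\Phi^\lambda_s=(1-\lambda)\Phi_s+\lambda c$ otherwise. A fixed point of $\Phi^\lambda$ lies in $(X^\circ)^q$, and its restrictions to the two blocks lie in $U$. Components are closed in $U$, so a fixed point in the closure of $O$ belongs to $O$. The homotopy therefore preserves the degree. The map $\id-\Phi^1$ is the product of two copies of $H$ and of the maps $z_s-c$ on the remaining coordinates. Hence
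$$\deg(\id-\Phi,O)=d(C)\,d(C')\ne0 .$$
So $O$ contains a fixed point of $\Phi$, and (\ref{slide}) gives $C=C'$. There is thus a single component $C$ of nonzero degree, and $d(C)=1$.

Finally, let $O_1=\{z\in(X^\circ)^q:z|_S\in C\}$. The same homotopy with one block gives $\deg(\id-\Phi,O_1)=1$. By (\ref{slide}), all fixed points in $O_1$ lie in the invariant open set $O_2=\bigcap_{k=0}^{q-1}\rho^k(O_1)$, so $\deg(\id-\Phi,O_2)=1$. By (D2), one of these fixed points is fixed by $\rho$. It is a constant sequence, and its value is a fixed point of $B\circ V$.
\end{proof}

Components of degree zero can be removed by a small change of the map. This idea is familiar; see Govindan and Wilson (2005) and Govindan, Laraki and Pahl (2023) for games, and Brown (2006) for approximate fixed points. We need the following form.

\begin{lemma}\label{correct}
There is a continuous map $F:X^S\to X^S$ such that $z^*$ is its only fixed point, $F$ is constant near $z^*$, and $|F_s(z)-\Phi_s(z)|\le2\gamma$ for all $z$ and all inner $s$.
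\end{lemma}

\begin{proof}
Use (D1) to remove the zeros of $H$ in the components other than $C$. Next, change $H$ inside a ball of $C$ centered at $z^*$ so that it equals $z-z^*$ near $z^*$. Its degree on $C$ is still $1$. The complement in $C$ of a small enough closed ball around $z^*$ is connected, and the degree on it is $1-1=0$. Apply (D1) there. We get a continuous map $H'$ that vanishes only at $z^*$, equals $z-z^*$ near $z^*$, and equals $H$ outside a compact set $K\subset U$. We may assume that $K$ is a neighborhood of $z^*$.

Let $\kappa>0$ be smaller than $\gamma$ and than the distance from $K$ to the boundary of $X^S$. By Tietze's theorem there is a continuous $\chi:X^S\to(0,1]$ equal to $\kappa/\max(\kappa,|H'|)$ on $K$ and to $1$ outside $U$. Put
$$F(z)=z-\chi(z)H'(z).$$
Its only fixed point is $z^*$, and $F=z^*$ near $z^*$.

If $z\in K$, then $|F(z)-z|\le\kappa$. So $F(z)\in X^S$, and the required bound holds because $z\in U$. If $z\notin K$, then $F(z)$ is a convex combination of $z$ and $z-H(z)$, and so belongs to $X^S$. In that case, for inner $s$,
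$$|F_s(z)-\Phi_s(z)|=(1-\chi(z))\,|z_s-\Phi_s(z)|,$$
which is less than $\gamma$ in $U$ and zero outside $U$.
\end{proof}

We now turn $F$ into a finite game $\Gamma$. Its players are called \emph{agents}. Each agent belongs to a player of $G$ and has that player's actions.

For each player $i$, choose $\nu_1,\dots,\nu_M$ by lemma \ref{smooth}, outside the tie hyperplanes of the finitely many vectors $\pi_s(z^*)_\tau$, where $s$ is inner and $\tau$ is a type of $i$. (The list and its length depend on $i$.) For each inner $s$ and each $\tau$ there are $M$ \emph{ordinary agents} $(s,\tau,m)$, whose average mixed action is denoted by $x_{s,\tau}$. For each $s\in S$ and each $\tau$ there is also a finite group of \emph{steering agents}, whose average mixed action is denoted by $y_{s,\tau}$. All these agents belong to the player of $\tau$. Put
\begin{equation}\label{agg}
z_s=(1-\eta)x_s+\eta y_s\ \text{ for inner }s,\qquad z_s=y_s\ \text{ for outer }s.
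\end{equation}
The payoffs of the actions of agent $(s,\tau,m)$ are given by the vector
\begin{equation}\label{pay}
\pi_s(z)_\tau+e_i(\nu_m),
\end{equation}
which is multilinear in the mixed actions of the other agents. At $z=z^*$ every ordinary agent has a single best reply. Let $x^*$ be the resulting value of $x$.

Write $o=(x,z)$, a vector in $[0,1]^D$ for some $D$, and let $o^*=(x^*,z^*)$. Each coordinate of $o$ is a linear function of the mixed actions of agents of a single player. The number $D$ does not depend on the number of steering agents.

It remains to specify the steering agents, together with further agents called \emph{gates}. The payoff of each of their actions will be an affine function of the mixed actions of agents belonging to other players. A gate may be indifferent and then behave unpredictably. We handle this by the averaging device of Daskalakis, Goldberg and Papadimitriou (2009) and Chen, Deng and Teng (2009).

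\begin{lemma}\label{control}
Let $Y:\R^D\to X^S$ and $r,\zeta>0$. One can choose finitely many steering agents and gates, with payoffs as just described, and a distinguished action for each, so that the following holds whenever all of them play best replies.
\begin{itemize}
\item[(a)] $y$ is within $\zeta$ of the convex hull of $\{Y(\lambda):\lambda\in o^*+r\Z^D,\ |\lambda-o|<r\}$.
\item[(b)] If $|o-o^*|<r/3$, then the distinguished action of each of them is its only best reply.
\end{itemize}
\end{lemma}

\begin{proof}
Gates belong to player 1 or player 2. Label two actions of each of these players $0$ and $1$. A gate with \emph{input} $\varphi$ earns $\varphi$ from action $1$, zero from action $0$, and $-1$ from any other action. Its only best reply is $1$ if $\varphi>0$, and $0$ if $\varphi<0$.

A gate with input $o_j-h$ compares the coordinate $o_j$ with a threshold $h$. At least one of players 1 and 2 can own such a gate, since $o_j$ involves a single player. If $p$ and $p'$ are the probabilities with which two gates of one player choose $1$, then gates of the other player with inputs $p-\frac12$, $\frac12-p$ and $p+p'-\frac32$ compute a copy, a negation and a conjunction. Copies move bits from one player to the other. So any Boolean function of finitely many comparisons is computed by an acyclic network of gates, and its output may be given to either player.

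Such a network can prescribe an action to a steering agent. For each action $a$, a gate of another player computes the bit ``$a$ is prescribed'', and the agent's payoff from $a$ is the probability that this gate plays $1$. If none of the comparisons is an equality, then by induction along the network every gate and steering agent has the intended action as its only best reply.

Take integers $J>D$ and $J'$ with $D/J+1/J'\le\zeta$, and distinct numbers $h_1,\dots,h_J$ in $(\frac13,\frac23)$. We build $J$ separate networks. Network $k$ compares each $o_j$ with all the thresholds $o^*_j+r(l+h_k)$, $l\in\Z$, that lie in $[0,1]$. If there is no equality, the results determine the point $\lambda\in o^*+r\Z^D$ such that
$$\lambda_j-r(1-h_k)<o_j<\lambda_j+rh_k\qquad\text{for all }j,$$
and $|\lambda-o|<r$. The network has $J'$ steering agents for each $(s,\tau)$. It prescribes to them pure actions whose frequencies are within $1/J'$ of $Y(\lambda)_{s,\tau}$.

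A given coordinate $o_j$ equals a threshold in at most one network. So all but at most $D$ networks work as intended, which gives (a). If $|o-o^*|<r/3$, there is no equality in any network, and each one finds $\lambda=o^*$ with the same comparison results as at $o^*$. This gives (b).
\end{proof}

We apply the lemma to the map
$$Y_s(x,z)=\mathrm{pr}\Big(\frac{F_s(z)-(1-\eta)x_s}{\eta}\Big)\ \text{ for inner }s,\qquad
Y_s(x,z)=F_s(z)\ \text{ for outer }s.$$
Here $\mathrm{pr}$ is the Euclidean projection onto $X$, and $F$ is extended beyond $X^S$ by composing it with the Euclidean projection onto $X^S$. Thus $Y$ is continuous on $\R^D$.

Choose $r_0>0$ so small that, whenever $|z-z^*|\le2r_0$, we have $F(z)=z^*$ and each ordinary agent has the same single best reply as at $z^*$. By lemma \ref{correct} and compactness, there is $r_1>0$ such that for $z\in X^S$,
\begin{equation}\label{usc}
|z-F(z)|<r_1\quad\Longrightarrow\quad|z-z^*|<r_0 .
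\end{equation}
Choose $r\in(0,r_0)$ so that $|Y(\lambda)-Y(o)|\le r_1/2$ whenever $o\in[0,1]^D$ and $|\lambda-o|<r$. Finally, take any positive $\zeta<\min(r_1/2,r/3)$. This defines $\Gamma$.

\begin{lemma}\label{unique}
The game $\Gamma$ has a unique Nash equilibrium. It is strict and satisfies $|z-z^*|\le\zeta$.
\end{lemma}

\begin{proof}
Consider any Nash equilibrium; there is at least one. By lemma \ref{smooth}, $|x_s-b(\pi_s(z))|\le\gamma$ for inner $s$. Moreover,
$$\frac{F_s(z)-(1-\eta)x_s}{\eta}
=c+\frac{F_s(z)-\Phi_s(z)+(1-\eta)\big(b(\pi_s(z))-x_s\big)}{\eta}.$$
The last fraction has norm at most $3\gamma/\eta=1/\max_i\#A_i$, and its coordinates sum to zero for each type. So the left-hand side lies in $X$, and the projection in the definition of $Y_s$ has no effect. By (\ref{agg}), $z_s-F_s(z)$ equals $\eta(y_s-Y_s(o))$ for inner $s$, and $y_s-Y_s(o)$ for outer $s$. Therefore
\begin{equation}\label{err}
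|z-F(z)|\le|y-Y(o)|.
\end{equation}

By lemma \ref{control}(a), the right-hand side is at most $r_1/2+\zeta<r_1$. So (\ref{usc}) gives $|z-z^*|<r_0$. Hence $F(z)=z^*$, each ordinary agent plays its single best reply at $z^*$, and $x=x^*$.

Now let $\lambda\in o^*+r\Z^D$ with $|\lambda-o|<r$. Its $x$-part must be $x^*$, and its $z$-part is within $2r_0$ of $z^*$. Thus $Y(\lambda)=Y(o)$. A second use of lemma \ref{control}(a) and (\ref{err}) gives $|z-z^*|\le\zeta<r/3$. By lemma \ref{control}(b), the steering agents and gates play their distinguished actions. The action of every agent is now determined, and it is that agent's only best reply.
\end{proof}

The last ingredient is the following result of Viossat (2008, section 3, remark 4): \emph{if a finite game has a unique Nash equilibrium and this equilibrium is strict, then the same profile is the unique Nash equilibrium, and is strict, in every game with close enough payoffs.}

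\begin{proof}[Proof of proposition \ref{main}]
We define an elaboration $\E_\xi$ for each $\xi>0$. The types of player $i$ are her agents in $\Gamma$ and one \emph{committed type} for each action $a_i$. Let $T'$ be the set of type profiles. The prior is proportional to the sum of three measures.

(i) The \emph{main} measure has mass one. Draw $t$ according to $P$ and, independently, $\theta$ uniformly in $\{2-w,\dots,\ell\}$. Each player $i$ gets a signal $s_i=\theta+k_i$, where the $k_i$ are independent and uniform on $\{0,\dots,w-1\}$. Then, independently across players, her type is drawn among the agents attached to $(s_i,t_i)$. If $s_i$ is inner, it is a uniformly chosen ordinary agent with probability $1-\eta$, and a uniformly chosen steering agent with probability $\eta$. If $s_i$ is outer, it is a uniformly chosen steering agent.

(ii) Let $\alpha=(s,\tau,m)$ be an ordinary agent of player $i$, with probability $p_\alpha$ under the main measure. For each $a_{-i}$, give mass $\eta\,p_\alpha\,\nu_m(a_{-i})$ to the profile in which $\alpha$ meets the types committed to $a_{-i}$.

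(iii) Give mass $\xi$ to every profile in $T'$.

A committed type earns $1$ from its action and $0$ from the others. An ordinary agent has payoff $u_i(a,t)$ at the profiles charged by the main measure, where $t$ is the underlying type profile of $\E$, and payoff $g_i(a)$ at all other profiles. In particular, $(s,\tau,m)$ is normal if $\tau$ is normal.

The prior has full support. Hence a type $t_i'$ can be given any interim payoff of the form
\begin{equation}\label{any}
\sum_{t'_{-i}}\psi\big(a_i,\sigma_{-i}(t'_{-i}),t'_{-i}\big),
\end{equation}
by letting its payoff be $\psi$ divided by the conditional probability of $t'_{-i}$. This covers all affine functions of the mixed actions of other players' types. We give the steering agents and gates exactly their payoffs in $\Gamma$.

View $\E_\xi$ as a finite game among types, with interim payoffs. As $\xi\to0$ these games converge to a game $\Gamma'$. Under the main measure, an inner signal $s$ makes $\theta$ uniform on $\{s-w+1,\dots,s\}$. Given $\theta$ and $t$, the opponents act independently according to $\bar z_\theta$. So when the committed types play their dominant actions, the payoff of $(s,\tau,m)$ in $\Gamma'$ is a positive multiple of (\ref{pay}). By lemma \ref{unique}, $\Gamma'$ has a unique and strict equilibrium. By Viossat's result, this profile is also the unique equilibrium of $\E_\xi$, and is strict, for small $\xi$.

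Measures (ii) and (iii) have total mass at most $\eta\sum_i\#A_{-i}+\xi\,\#T'$. Under the main measure, some player fails to be normal with probability at most $\varepsilon+n\eta+2w/\ell$. The equilibrium outcome under the main measure is the average over $\theta$ of the outcomes in $\E$ of the profiles $\bar z_\theta$, and $|\bar z_\theta-\sigma^*|\le\zeta$.

Now choose first $\eta$ small, which determines $\gamma$ and $w$; then $\ell$ large; then $\zeta$ small; and last $\xi$ small. These estimates and (\ref{near}) show that $\E_\xi$ is an $(\varepsilon+\delta)$-elaboration whose equilibrium outcome is within $\delta$ of an equilibrium outcome of $\E$.
\end{proof}

\begin{proof}[Proof of proposition \ref{char}]
The sets $L_\varepsilon$ are compact and shrink as $\varepsilon$ decreases. They are convex, because a public lottery between two $\varepsilon$-elaborations with a unique and strict equilibrium is again such an elaboration. An equilibrium outcome of an $\varepsilon$-elaboration satisfies the incentive constraints of correlated equilibrium in $G$ up to $O(\varepsilon)$, as one sees by summing over normal types. So $L(G)$ is a compact convex set of correlated equilibria.

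Let $\delta\to0$ in proposition \ref{main}. Since the equilibrium set of $\E$ is compact, we find that every finite $\varepsilon$-elaboration has an equilibrium whose outcome lies in $L_{\varepsilon'}$ for all $\varepsilon'>\varepsilon$. Taking $G$ itself shows that $L(G)$ contains a Nash equilibrium.

Next let $\E$ be any $\varepsilon$-elaboration, with $\varepsilon>0$. Take finite product sets $T^k$ increasing to $T$, condition $P$ on $T^k$, and delete the types of probability zero. For large $k$ this gives a finite $2\varepsilon$-elaboration, which has an equilibrium $\sigma^k$ with outcome in $L_{3\varepsilon}$. Along a subsequence, $\sigma^k$ converges at every type. By dominated convergence, interim payoffs and outcomes converge too. So the limit is an equilibrium of $\E$ with outcome in $L_{3\varepsilon}$. By compactness, $L_{3\varepsilon}$ lies in any given neighborhood of $L(G)$ when $\varepsilon$ is small. Hence $L(G)$ is robust, and so is every closed set containing it.

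Conversely, let $\M$ be closed and robust, and let $\delta>0$. For small $\varepsilon$, an $\varepsilon$-elaboration with a unique equilibrium must have its outcome within $\delta$ of $\M$. So every point of $L(G)$ is within $\delta$ of $\M$. As $\delta$ is arbitrary, $L(G)\subseteq\M$.
\end{proof}

\section{Remarks and related results}

\hspace{0.5cm}1. The definition of robustness asks for \emph{some} equilibrium of each elaboration to be near $\M$. Two robust sets might therefore rely on different equilibria of the same elaboration. Proposition \ref{char} shows that, without duplicate actions, any intersection of closed robust sets is nevertheless robust. Conclusions drawn from different sufficient conditions can thus be combined. Moreover, if $\M$ is not robust, there is always a witness of the simplest kind: a sequence of finite elaborations with $\varepsilon\to0$, each with a unique and strict equilibrium, whose outcomes converge to a point outside $\M$.\\

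2. For a game without duplicate actions, the singleton $\{\mu\}$ is robust exactly when $L(G)=\{\mu\}$. So every robust equilibrium, even a mixed one, is a limit of unique and strict equilibria. By the results of Kajii and Morris (1997), this applies to a unique correlated equilibrium, hence to the open set of games studied by Viossat (2008) once those with duplicate actions are removed. If there is no robust equilibrium, then by convexity a continuum of outcomes are such limits. Kajii and Morris give an open set of three-player games whose only Nash equilibrium is not robust. In those without duplicate actions, $L(G)$ contains this equilibrium and also correlated equilibria that are not Nash equilibria.\\

3. The assumption on duplicate actions cannot simply be dropped. Suppose that all payoffs of $G$ are zero. In any elaboration one can assign arbitrary actions to the normal types and complete this to an equilibrium. So no $\varepsilon$-elaboration with $\varepsilon<1$ has a unique equilibrium. Every pure action profile is then robust, and there is no smallest robust set.\\

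4. In an $\varepsilon$-elaboration, most types have exactly the payoffs of $G$. Morris, Oyama and Takahashi (2023) allow these payoffs to be slightly different. Call $t_i$ \emph{$\eta$-normal} if
$$\sum_{t_{-i}}P(t_{-i}\mid t_i)\max_a|u_i(a,t)-g_i(a)|\le\eta,$$
and call $\E$ an \emph{$(\varepsilon,\eta)$-elaboration} if all players are $\eta$-normal with probability at least $1-\varepsilon$. A closed set $\M$ is \emph{strictly robust} if for every $\delta>0$ there are $\varepsilon,\eta>0$ such that every $(\varepsilon,\eta)$-elaboration has an equilibrium outcome within $\delta$ of $\M$. Rare types of the kind used above show that this is generically no stronger than robustness.

\begin{proposition}\label{strict}
Suppose that each action of each player $i$ is either the only best reply to some belief in $\Delta(A_{-i})$, or a best reply to no belief. Then every robust closed set is strictly robust.
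\end{proposition}

\begin{proof}
There are $\kappa>0$ and an integer $J$ with the following two properties. An action of the second kind falls short of the best reply by at least $\kappa$, at every belief. For each action $a_i$ of the first kind, there is a list of $J$ profiles in $A_{-i}$ against whose uniform mixture $a_i$ beats every other action by at least $\kappa$. Attach arbitrary lists of length $J$ to the actions of the second kind.

Let $\M$ be robust, let $\delta>0$, and let $\varepsilon_0$ correspond to $\delta$ in the definition of robustness. Take $\varepsilon,\eta>0$ with
$$3\eta<\kappa,\qquad 4n\eta/\kappa<\delta,\qquad \varepsilon+4n\eta/\kappa<\varepsilon_0 .$$
Let $\E$ be a finite $(\varepsilon,\eta)$-elaboration, with interim payoffs $V_\tau$, and let $M\ge\max_i\#A_i/\eta$ be an integer.

Split each type $\tau$ into $M$ equally likely types $(\tau,m)$, independently across players. This defines a main measure of mass one. Let $z_\tau$ be the average mixed action of the types $(\tau,m)$. If $\tau$ is not $\eta$-normal, they keep the payoffs $u_i$ at the profiles charged by the main measure, and have payoffs $g_i$ elsewhere.

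If $\tau$ is $\eta$-normal, give $\alpha=(\tau,m)$ the payoffs $g_i$ everywhere, and let $p_\alpha$ be its main probability. Add an \emph{adviser}, a new type of the same player $i$, with interim payoffs
$$V_\tau(z)+\frac{m}{M^2}\,(1,2,\dots,\#A_i).$$
For $j=1,\dots,J$, add a profile of mass $4\eta p_\alpha/(\kappa J)$ in which $\alpha$ meets new types of all the opponents. Each of these types earns the probability that its action agrees with the $j$th profile in the list attached to the adviser's action. Finally, add a small mass $\xi$ to every type profile and normalize. The payoffs of the new types have the form (\ref{any}), so they can be realized. For small $\xi$ we obtain an $\varepsilon_0$-elaboration. Take an equilibrium of it with outcome within $\delta$ of $\M$.

Suppose that the adviser of $\alpha$ has a single best reply $a_i$. Under $V_\tau(z)$, this action is optimal up to $\#A_i/M\le\eta$. Under $g_i$ and the main measure, it is therefore optimal up to $3\eta<\kappa$, so it is of the first kind. The types that $\alpha$ meets in the $J$ added profiles play the list attached to $a_i$. This raises the advantage of $a_i$ over every other action by at least $4\eta$. So for small $\xi$, type $\alpha$ plays $a_i$.

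Two given actions are tied for at most one of the $M$ advisers attached to $\tau$. Hence all but $(\#A_i)^2$ of the types $(\tau,m)$ play actions that are optimal under $V_\tau(z)$ up to $\#A_i/M$. If $\tau$ is not $\eta$-normal, the types $(\tau,m)$ play actions that are optimal under $V_\tau(z)$ up to an error that vanishes with $\xi$. Let $M\to\infty$, with $\xi\to0$ fast enough. Every limit point of $z$ is an equilibrium of $\E$. The added mass is at most $4n\eta/\kappa+o(1)$, so the outcome of this equilibrium is within $2\delta$ of $\M$.

Finally, the large finite truncations of a countable $(\varepsilon/2,\eta/2)$-elaboration are $(\varepsilon,\eta)$-elaborations. The limit argument in the proof of proposition \ref{char} extends the conclusion to such an elaboration.
\end{proof}

The hypothesis says that, for every $a_i$,
$$\max_{\beta\in\Delta(A_{-i})}\ \min_{a_i'\ne a_i}\ [g_i(a_i,\beta)-g_i(a_i',\beta)]\ne0 .$$
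This is an open and dense condition. So on an open dense set of games, $L(G)$ is also the smallest closed strictly robust set.\\

5. The earlier constructions for special classes of games give more in two respects. Their perturbed types have dominant actions, and uniqueness follows from iterated dominance. Our gates and steering agents react to other types, as the definition of Kajii and Morris (1997) permits, and we prove uniqueness of equilibrium only. Restricting the perturbed types to have dominant actions changes the notion of a robust set (Takahashi, 2020), and we make no claim about that notion. Nor does the proof give a procedure for computing $L(G)$ from the payoffs. It would be interesting to know how many types are needed, as a function of $\varepsilon$, to make the equilibrium unique.

\section*{References}
{\small
\begin{list}{}{\leftmargin=1.5em \itemindent=-1.5em \itemsep=0pt}
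\item Brown, R.F. (2006). Epsilon Nielsen fixed point theory. \emph{Fixed Point Theory and Applications} 2006.
\item Carlsson, H. and E. van Damme (1993). Global games and equilibrium selection. \emph{Econometrica} 61.
\item Chen, X., X. Deng and S.-H. Teng (2009). Settling the complexity of computing two-player Nash equilibria. \emph{Journal of the ACM} 56.
\item Daskalakis, C., P. Goldberg and C. Papadimitriou (2009). The complexity of computing a Nash equilibrium. \emph{SIAM Journal on Computing} 39.
\item Frankel, D., S. Morris and A. Pauzner (2003). Equilibrium selection in global games with strategic complementarities. \emph{Journal of Economic Theory} 108.
\item Govindan, S., R. Laraki and L. Pahl (2023). On sustainable equilibria. \emph{Journal of Economic Theory} 213.
\item Govindan, S. and R. Wilson (2005). Essential equilibria. \emph{Proceedings of the National Academy of Sciences} 102.
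\item Harsanyi, J. (1973). Games with randomly disturbed payoffs. \emph{International Journal of Game Theory} 2.
\item Hirsch, M. (1976). \emph{Differential Topology}. Springer.
\item Kajii, A. and S. Morris (1997). The robustness of equilibria to incomplete information. \emph{Econometrica} 65.
\item Kudekar, S., T. Richardson and R. Urbanke (2011). Threshold saturation via spatial coupling. \emph{IEEE Transactions on Information Theory} 57.
\item Morris, S., D. Oyama and S. Takahashi (2023). Strict robustness to incomplete information. \emph{Japanese Economic Review} 74.
\item Morris, S., D. Oyama and S. Takahashi (2024). Implementation via information design in binary-action supermodular games. \emph{Econometrica} 92.
\item Morris, S., R. Rob and H.S. Shin (1995). $p$-Dominance and belief potential. \emph{Econometrica} 63.
\item Morris, S. and T. Ui (2005). Generalized potentials and robust sets of equilibria. \emph{Journal of Economic Theory} 124.
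\item Morris, S. and T. Ui (2026). Incomplete information robustness. arXiv:2502.19075.
\item Oyama, D. and S. Takahashi (2020). Generalized belief operator and robustness in binary-action supermodular games. \emph{Econometrica} 88.
\item Oyama, D. and O. Tercieux (2010). Robust equilibria under non-common priors. \emph{Journal of Economic Theory} 145.
\item Rubinstein, A. (1989). The electronic mail game. \emph{American Economic Review} 79.
\item Takahashi, S. (2020). Non-equivalence between all and canonical elaborations. \emph{Japanese Economic Review} 71.
\item Viossat, Y. (2008). Is having a unique equilibrium robust? \emph{Journal of Mathematical Economics} 44.
\item Weinstein, J. and M. Yildiz (2007). A structure theorem for rationalizability with application to robust predictions of refinements. \emph{Econometrica} 75.
\end{list}}

\end{document}
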